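\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rque}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\np}{\nabla_{\!\perp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Oc}{\mathcal O}
\newcommand{\ini}{{\mathrm{in}}}

\title[From Vlasov-Maxwell to gyrokinetics and reduced MHD]{From Vlasov-Maxwell to gyrokinetics and reduced magnetohydrodynamics}
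\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study small anisotropic fluctuations of a uniformly magnetized collisionless plasma. From global weak solutions of the three-dimensional relativistic Vlasov-Maxwell system, we derive the nonlinear electromagnetic gyrokinetic system (at the scale of the Larmor radius) and ideal reduced magnetohydrodynamics (at larger scales), with first order rates. Both limits follow from one relative entropy estimate with correctors.
\end{abstract}

\maketitle

\section{The gyrokinetic scaling of the Vlasov-Maxwell system}

\subsection{The Vlasov-Maxwell system near a magnetized equilibrium}

Consider a collisionless plasma made of finitely many species $s$, with masses $m_s>0$ and charges $q_s\neq0$. The speed of light is $1$, so that a particle of momentum $p\in\R^3$ has energy $\gamma_s=\sqrt{m_s^2+|p|^2}$ and velocity $v_s=p/\gamma_s$. We usually drop the index $s$, and $\sum$ denotes a sum over species. The distribution functions $f_s(t,x,p)\ge0$ and the fields solve
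\begin{equation}\label{VM0}
\left\{
\begin{aligned}
&\pa_t f+v\cdot\na_x f+q(E+v\times B)\cdot\na_p f=0,\\
&\pa_tE=\na\times B-\sum q\int vf\,dp,\qquad \pa_tB=-\na\times E,\\
&\na\cdot E=\sum q\int f\,dp,\qquad \na\cdot B=0.
\end{aligned}
\right.
\end{equation}
Let $b=(0,0,1)$, and fix thermal distributions with zero total charge:
\[
\mu_s=c_se^{-\gamma_s/T_s},\qquad n_s=\int\mu_s\,dp,\qquad \sum q_sn_s=0 .
\]
Then $(f,E,B)=(\mu,0,b)$ is a steady state. The numbers $m_s$, $q_s$, $c_s>0$, $T_s>0$ are otherwise arbitrary. They are fixed throughout, and all constants may depend on them. In particular the Larmor radii and the Debye lengths are of order one.

\subsection{The gyrokinetic scaling}

Turbulent fluctuations in a magnetized plasma are typically small, slow compared with the gyration of the particles, and elongated along the magnetic field. Let $\eps$ be their amplitude and $1/\delta$ their wavelength across $b$, with $\eps,\delta\in(0,1]$. The usual ordering \cite{FC,Howes,Schek} amounts to setting
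\[
\tilde t=\eps\delta t,\qquad \tilde x=(\delta x_1,\delta x_2,\eps\delta x_3),\qquad E=\eps\tilde E,\qquad B=b+\eps\tilde B .
\]
We remove the tildes and take $x\in\T^3=(\R/2\pi\mathbb Z)^3$. We write $x_\perp=(x_1,x_2)$ and
\[
\np=(\pa_1,\pa_2,0),\qquad \na_\eps=\np+\eps b\,\pa_3,\qquad
D_0=\pa_t+\frac1\eps v\cdot\na_\eps+\frac q{\eps\delta}(v\times b)\cdot\na_p .
\]
System \eqref{VM0} becomes
\begin{equation}\label{VM}
\left\{
\begin{aligned}
&Df:=D_0f+\frac q\delta(E+v\times B)\cdot\na_pf=0,\\
&\eps\pa_tE=\na_\eps\times B-j,\qquad \eps\pa_tB=-\na_\eps\times E,\\
&\na_\eps\cdot E=\rho,\qquad \na_\eps\cdot B=0,\qquad
(\rho,j)=\frac1{\eps\delta}\sum q\int(1,v)f\,dp .
\end{aligned}
\right.
\end{equation}

Two limits are expected. For $\delta=1$ and $\eps\to0$, one should find the \emph{nonlinear electromagnetic gyrokinetic system} of Frieman and Chen \cite{FC}, in the homogeneous setting of \cite{Howes,Schek} (see \cite{BC} for the relativistic theory and \cite{BH} for a review). If also $\delta\to0$, one should find the \emph{reduced magnetohydrodynamics} (reduced MHD) of Kadomtsev and Pogutse \cite{KP} and Strauss \cite{Str}. That this fluid model remains valid without collisions is shown formally in \cite{Schek}. These two systems are the standard models of low frequency plasma turbulence. As far as we know, neither has been rigorously derived from \eqref{VM0}.

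The closest mathematical results are the following.
\begin{itemize}
\item \emph{Imposed magnetic field, vanishing Larmor radius}: Golse and Saint-Raymond \cite{GSR} and Brenier \cite{Br} for the Vlasov-Poisson system, Filbet and Rodrigues \cite{FR} for given fields.
\item \emph{Imposed magnetic field, finite Larmor radius}: Fr\'enod and Sonnendr\"ucker \cite{FS}, Bostan \cite{Bo2}, Ghendrih, Hauray and Nouri \cite{GHN}, Han-Kwan \cite{HK3D}.
\item \emph{Self-consistent magnetic field}: Brenier, Mauser and Puel \cite{BMP} and Puel and Saint-Raymond \cite{PSR} derive electron MHD for one cold species. Bostan \cite{Bo1} obtains a planar guiding center model. Cheverry and Ibrahim \cite{CI} prove uniform estimates for dilute magnetized plasmas.
\item \emph{Other starting points}: reduced MHD from compressible MHD (Guillard \cite{Gui}), the Hasegawa-Mima equation from a pressureless fluid (Butori, Flandoli and Tahraoui \cite{BFT}), viscous models from collisional equations (Ars\'enio and Saint-Raymond \cite{ASR}).
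\end{itemize}

In this paper we prove both limits, in three dimensions, for any temperatures and any number of species. The errors are $\Oc(\eps)$ and $\Oc(\eps+\delta)$, and no relation between $\eps$ and $\delta$ is required. The three systems are related as follows:
\[
\begin{array}{ccc}
\boxed{\text{Vlasov-Maxwell}}&\xrightarrow{\ \ \eps\to0\text{ (Theorem \ref{thmGK})}\ \ }&\boxed{\text{Gyrokinetics}}\\[3mm]
&{\scriptstyle \eps,\delta\to0\text{ (Theorem \ref{thmMHD})}}\ \searrow&\big\downarrow\ {\scriptstyle\delta\to0}\\[3mm]
&&\boxed{\text{Reduced MHD}}
\end{array}
\]

Our strategy is the one used by Han-Kwan \cite{HK} to derive the Korteweg-de Vries and Zakharov-Kuznetsov equations from the Vlasov-Poisson system. One works with global weak solutions, so that no uniform lifespan has to be proved. One modulates a conserved functional of $L\log L$ type, with correctors chosen to cancel the singular terms. Finally, one takes two limits at once, so that the vertical arrow above is never used. The method goes back to Yau \cite{Yau} and, for the Vlasov equation, to Brenier \cite{Br}. It was applied around stable homogeneous equilibria by Han-Kwan and Hauray \cite{HKH}.

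In \cite{HK} the ions are cold and the modulation is affine in the velocity, so that the local conservation laws suffice. Here the plasma is hot, and the correctors depend on $p$ in a general way. Testing the Vlasov equation with them produces the product of a density, which lies in $L^{4/3}$, and a field, which lies in $L^2$. This product is not even defined. We therefore pair the correctors only with the part of $f$ lying below a multiple of $\sqrt\mu$. This part has fluctuations in $L^2$ with an exponential weight, while the whole kinetic energy of the rest is bounded by the relative entropy. Truncations of this kind are familiar for the Boltzmann equation \cite{SR}. The affine part of the modulation is treated with the Maxwell stress tensor, as in \cite{BMP,PSR}.

The scope of the results is as follows. The data are well prepared, and convergence holds while the limit solution is smooth. The equilibrium is homogeneous, so the curved fields and background gradients of \cite{FC} are not covered. The gyrokinetic system keeps the Debye term and the relativistic velocity, which are often neglected in a second approximation.

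\subsection{Organization of the paper}
Section \ref{sec2} contains the gyrokinetic limit (Theorem \ref{thmGK}), together with a stability estimate which is uniform in $\eps$ and $\delta$. Section \ref{sec3} uses this estimate, with other correctors, to derive reduced MHD (Theorem \ref{thmMHD}). The two appendices deal with the Cauchy problems for \eqref{VM} and for the gyrokinetic system.

\section{From the Vlasov-Maxwell system to the gyrokinetic system}\label{sec2}

\subsection{Preliminaries}

Integrals with no indicated measure are taken over $\T^3$ or $\T^3\times\R^3$, and $\|\cdot\|$ is the norm of $L^2(\T^3)$. For a family $\psi=(\psi_s)$ we set
\[
\varrho[\psi]=\sum\frac qT\int\mu\psi\,dp,\qquad J[\psi]=\sum\frac qT\int\mu v\psi\,dp .
\]
We also set $\kappa=\sum q^2n/T$ and $\kappa'=\sum q^2n$. Since $T\na_p\mu=-v\mu$, we have $\int\mu\,p\otimes v\,dp=nT\,\mathrm{Id}$. Hence $\varrho[q]=\kappa$ and $J[qp_3]=\kappa'b$.

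Let $\eta(y|z)=y\log(y/z)-y+z\geq0$. Formally, \eqref{VM} conserves the masses, the entropies and the energy, and therefore the free energy
\begin{equation}\label{W}
\Wc(t)=\sum\frac T{\eps^2}\int\overline{\eta(f|\mu)}+\frac12\|E\|^2+\frac12\|B\|^2 .
\end{equation}
The bar is only relevant for weak solutions. Those of DiPerna and Lions \cite{DL} are weak limits, and we keep track of the associated Young measures. Thus each species carries a measurable family $\nu_{t,x,p}$ of probability measures on a bounded interval of $\R_+$, and we write
\[
\overline{\Phi(f)}=\int\Phi(\xi)\,d\nu_{t,x,p}(\xi),\qquad f=\int\xi\,d\nu_{t,x,p}(\xi).
\]

We also need a weak form of the Lorentz force. Let $\sigma=E\otimes E+B\otimes B-\frac12(|E|^2+|B|^2)\mathrm{Id}$. For a smooth vector field $u(t,x)$, set
\[
\Mc_u(E,B)(t)=-\eps\Big[\int u\cdot(E\times B)\Big]_0^t+\int_0^t\!\!\int\big(\eps\,\pa_tu\cdot(E\times B)-\sigma:\na_\eps u\big).
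\]
For arbitrary smooth $E$ and $B$, integration by parts gives
\begin{multline}\label{stress}
\Mc_u(E,B)=\int_0^t\!\!\int u\cdot\Big((\na_\eps\cdot E)E+(\na_\eps\cdot B)B\\
+(\na_\eps\times B-\eps\pa_tE)\times B+(\na_\eps\times E+\eps\pa_tB)\times E\Big).
\end{multline}
For a smooth solution of \eqref{VM}, this equals $\int_0^t\int u\cdot(\rho E+j\times B)$.

\begin{defi}\label{adm}
An \emph{admissible weak solution} of \eqref{VM} consists of Young measures as above, equal at $t=0$ to the Dirac masses at $f^\ini$, and of fields $E,B$ which are weakly continuous in time with values in $L^2(\T^3)$. They are required to satisfy the Maxwell equations in the sense of distributions and, for all $t\ge0$:

(i) For every smooth $\Phi(t,x,p,\xi)$ with compact support in $p$,
\begin{equation}\label{renorm}
\Big[\int\overline{\Phi(\cdot,f)}\Big]_0^t=\int_0^t\!\!\int\overline{(D\Phi)(\cdot,f)} .
\end{equation}

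(ii) $\Wc(0)<\infty$ and $\Dc(t):=\Wc(0)-\Wc(t)\ge0$.

(iii) For $\ell_s=p\cdot u(t,x)+a_s(t,x)$, with $u$ and $a_s$ smooth,
\begin{equation}\label{mom}
\Big|\frac1\eps\sum\Big(\Big[\int f\ell\Big]_0^t-\int_0^t\!\!\int fD_0\ell\Big)-\Mc_u(E,B)\Big|
\le C_0\|u\|_{C^1}\Big(\eps\Dc(t)+\int_0^t\Dc\Big).
\end{equation}
Here $C_0$ is a sufficiently large numerical constant, fixed once and for all.
\end{defi}

Taking $\Phi$ linear in $\xi$ shows that $(f,E,B)$ solves \eqref{VM} in the sense of distributions. Condition (iii) is the local conservation of the masses and of the momentum, the latter with a defect as in \cite{LM,PSR}. Classical solutions with fast decay in $p$ are admissible, with $\Dc=0$.

\begin{thm}\label{Cauchy}
Let $\eps,\delta\in(0,1]$. Let $0\le f^\ini\in L^\infty$ and $E^\ini,B^\ini\in L^2$ have finite free energy and satisfy the two divergence constraints in \eqref{VM}. Then \eqref{VM} has a global admissible weak solution with these data.
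\end{thm}

This follows from the construction of \cite{DL,Rein}, as we check in Appendix A.

We now describe the limit system, for $\delta=1$. The fast part of $D_0$ is $\eps^{-1}\Lc$, where
\[
\Lc=v\cdot\np+q(v\times b)\cdot\na_p .
\]
It annihilates the guiding center $X=x+q^{-1}p\times b$. Let $R_\alpha$ be the rotation of angle $\alpha$ around $b$. Let $\Gamma_\alpha$ be the gyration which sends $p$ to $R_\alpha p$ at fixed $X$. The generator of this group is $-(\gamma/q)\Lc$. The gyroaverage of a function $S(x,p)$ is $\langle S\rangle=\frac1{2\pi}\int_0^{2\pi}S\circ\Gamma_\alpha\,d\alpha$, which we view as a function of $(X,p)$. Integrating by parts in $\alpha$, we get
\begin{equation}\label{inv}
\langle\Lc S\rangle=0,\qquad \Lc\Big(\frac\gamma{2\pi q}\int_0^{2\pi}\alpha\,S\circ\Gamma_\alpha\,d\alpha\Big)=\langle S\rangle-S .
\end{equation}

The unknowns of the gyrokinetic system are functions $h_s(t,X,p)$, invariant under the rotations $R_\alpha$ of $p$. With $h^\circ(t,x,p)=h(t,x+q^{-1}p\times b,p)$, the system reads
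\begin{equation}\label{GK}
\left\{
\begin{aligned}
&\pa_th+v_3\pa_3h+\big(b\times\na_X\langle\chi\rangle\big)\cdot\na_Xh=q\,\pa_t\langle\chi\rangle,\qquad \chi=\phi-v\cdot A,\\
&-\Delta_\perp\phi+\kappa\phi=\varrho[h^\circ],\qquad -\Delta_\perp A=J[h^\circ].
\end{aligned}
\right.
\end{equation}
We require $h$, $\phi$ and $A$ to have zero mean in the two perpendicular space variables. Integrating $\Lc h^\circ=0$ against $\mu\,dp$ gives $\np\cdot J[h^\circ]=0$, so that $\np\cdot A=0$. A solution is called \emph{smooth} if $h$ is bounded together with all its derivatives.

\begin{thm}\label{GKcauchy}
Let $h^\ini$ be bounded with all its derivatives, invariant under the $R_\alpha$, and of zero mean in $X_\perp$. Then \eqref{GK} has a unique smooth solution with this datum on some interval $[0,t_0]$, $t_0>0$.
\end{thm}

The proof is in Appendix B.

\subsection{Formal derivation}

Let $\delta=1$. We look for a solution of the form
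\begin{equation}\label{ansatz}
f=\mu e^{\eps(\psi_0+\eps h_1)/T},\quad E=-\na_\eps\phi-\eps\pa_t(A+\eps A_1),\quad B=\na_\eps\times(A+\eps A_1),
\end{equation}
with $\np\cdot A=\np\cdot A_1=0$. Faraday's law then holds exactly. Set
\[
E_0=-\np\phi,\qquad B_0=\np\times A,\qquad F_0=E_0+v\times B_0 .
\]
At leading order, the Vlasov equation gives $\Lc(\psi_0+q\phi)=0$, that is,
\[
\psi_0=h^\circ-q\phi .
\]
The laws of Gauss and Amp\`ere then give the second line of \eqref{GK}. The next order yields:
\begin{itemize}
\item Vlasov equation:
\begin{equation}\label{c1}
\Lc h_1=-S,\qquad S:=(\pa_t+v_3\pa_3)h^\circ-q\pa_t\chi+qF_0\cdot\na_ph^\circ .
\end{equation}
\item Amp\`ere's law:
\begin{equation}\label{c2}
-\Delta_\perp A_1=J_1-\np(\pa_t\phi+\pa_3A_3),\qquad J_1:=J\Big[h_1+\frac{\psi_0^2}{2T}\Big].
\end{equation}
\end{itemize}
Here $A_3=b\cdot A$. The first line of \eqref{GK} is the solvability condition for these equations.

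\begin{lem}\label{corr}
Let $h$ be a smooth solution of \eqref{GK} on $[0,t_0]$. There exist smooth $h_1$ and $A_1$ satisfying \eqref{c1}, \eqref{c2} and $\np\cdot A_1=0$. Moreover $h_1$ and each of its derivatives are $\Oc(\gamma)$.
\end{lem}

\begin{proof}
We have $F_0=-\np\chi-\Lc A$, hence $v\cdot F_0=-\Lc\phi$ and $b\cdot F_0=-\Lc A_3$. By the chain rule,
\[
qF_0\cdot\na_ph^\circ=(F_0\times b)\cdot\na_Xh+qF_0\cdot\na_ph .
\]
Away from the axis $p_\perp=0$, the vector $\na_ph$ is a combination of $v$ and $b$ with coefficients invariant under $\Gamma_\alpha$. By \eqref{inv},
\[
\langle qF_0\cdot\na_ph^\circ\rangle=(b\times\na_X\langle\chi\rangle)\cdot\na_Xh .
\]
Thus \eqref{GK} says that $\langle S\rangle=0$. All derivatives of $S$ are bounded, so \eqref{inv} provides $h_1$ with the stated bounds. We may add to $h_1$ any function $c(t,x_3)\,qp_3$, and we choose $c$ so that $\int J_1\cdot b\,dx_\perp=0$.

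It remains to show that the right-hand side of \eqref{c2} has zero perpendicular divergence and zero mean in $x_\perp$. Let $g_0=\mu\psi_0/T$ and $g_1=\mu(h_1+\psi_0^2/2T)/T$. From \eqref{c1} and $\Lc\psi_0=qv\cdot E_0$ we get
\begin{equation}\label{g1}
(\pa_t+v_3\pa_3)g_0+\Lc g_1+q\na_p\cdot(F_0g_0)=-\frac{q\mu}T\,v\cdot(\pa_tA+b\,\pa_3\phi).
\end{equation}
Multiply by $q$, integrate in $p$ and sum. Since $\varrho[\psi_0]=-\Delta_\perp\phi$ and $J[\psi_0]=-\Delta_\perp A$, this gives $\np\cdot J_1=\Delta_\perp(\pa_t\phi+\pa_3A_3)$, which is the first condition.

Now multiply \eqref{g1} by $p$, integrate in $(x_\perp,p)$ and sum. The functions $g_0,\phi,A$ have zero mean, so that
\[
\int J_1\times b\,dx_\perp=-\int\big((\np\cdot E_0)E_0+(\np\times B_0)\times B_0\big)\,dx_\perp .
\]
The last integrand is a perpendicular divergence, because $\np\times E_0=0$ and $\np\cdot B_0=0$. This gives the second condition.
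\end{proof}

\subsection{Rigorous derivation}

Given an admissible weak solution and a reference state $(\psi,E',B')$, we define the relative entropy
\[
\Hc[\psi,E',B'](t)=\sum\frac T{\eps^2}\int\overline{\eta\big(f\,|\,\mu e^{\eps\psi/T}\big)}+\frac12\|E-E'\|^2+\frac12\|B-B'\|^2+\Dc(t).
\]
At $t=0$, the bar and the defect play no role. At later times, removing them can only decrease $\Hc$, by Jensen's inequality.

\begin{thm}\label{thmGK}
Let $h$ be a smooth solution of \eqref{GK} on $[0,t_0]$, and let $\delta=1$. There exist $C,\eps_0>0$ such that, for all $\eps\le\eps_0$ and every admissible weak solution of \eqref{VM}, the functional
\[
\Hc_\eps=\Hc\big[h^\circ-q\phi,\,-\np\phi,\,\np\times A\big]
\]
satisfies
\begin{equation}\label{estGK}
\forall t\in[0,t_0],\qquad \Hc_\eps(t)\le C\big(\Hc_\eps(0)+\eps^2\big).
\end{equation}
\end{thm}

\begin{rque}
The constant depends neither on the regularity of the data of \eqref{VM} nor on $\|f^\ini\|_{L^\infty}$. The values at $t=0$ of $\mu(1+\eps\psi_0/T)$, $-\np\phi$ and $\na_\eps\times A$ are allowed in Theorem \ref{Cauchy} for small $\eps$, and give $\Hc_\eps(0)=\Oc(\eps^2)$. Hence every smooth solution of \eqref{GK} is attained.
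\end{rque}

\begin{coro}\label{coroGK}
If in addition $\Hc_\eps(0)\le1$, then on $[0,t_0]$
\begin{multline*}
\sum\int\gamma\,\Big|\frac{f-\mu}\eps-\frac\mu T(h^\circ-q\phi)\Big|+\|E+\np\phi\|+\|B-\np\times A\|\\
\le C\big(\Hc_\eps(0)^{1/2}+\eps\big).
\end{multline*}
\end{coro}

Both proofs use the truncation announced in the introduction. Fix a smooth $\Theta:\R_+\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set
\[
M_s=3c_se^{-\gamma_s/(2T_s)},\qquad \beta(\xi,p)=\xi\,\Theta(\xi/M),\qquad k(\xi,p)=\frac{\xi^2\,\Theta'(\xi/M)}{2TM}.
\]
Then $0\le\beta\le\min(\xi,2M)$ and $\na_p\beta=kv$.

\begin{lem}\label{trunc}
Let $z=\mu e^{\eps\psi/T}$ and $z'=\mu e^{\eps\psi'/T}$, with $\eps|\psi|\le\gamma/4$ and $\eps|\psi'|\le\gamma/4$. For all $\xi\ge0$,
\begin{gather}
|\beta-z|^2\le CM\eta(\xi|z),\quad \gamma(\xi-\beta)\le4T\eta(\xi|z),\quad |k|\le C\min\big(M,\eta(\xi|z)\big),\label{t1}\\
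\eta(\xi|z')\le C\eta(\xi|z)+C\eps^2M|\psi-\psi'|^2.\label{t2}
\end{gather}
\end{lem}

\begin{proof}
Note that $M/z\ge3e^{\gamma/(4T)}$. If $\xi\le M$, then $\beta=\xi$, $k=0$, and Taylor's formula gives $\eta(\xi|z)\ge(\xi-z)^2/(2M)$. If $\xi\ge M$, then
\[
\eta(\xi|z)\ge\xi\big(\log(\xi/z)-1\big)\ge\frac{\gamma\xi}{4T}\ge\frac{mM}{4T},
\]
while $|\beta-z|+|k|\le CM$. This proves \eqref{t1}. Next,
\[
\eta(\xi|z')=\eta(\xi|z)+\big((\beta-z)+(\xi-\beta)\big)\log(z/z')+\eta(z|z').
\]
Here $|\log(z/z')|=\eps|\psi-\psi'|/T\le\gamma/(2T)$ and $\eta(z|z')\le\frac12M\log^2(z/z')$. So \eqref{t2} follows from \eqref{t1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coroGK}]
Let $z=\mu e^{\eps\psi_0/T}$. By \eqref{t1} and the Cauchy-Schwarz inequality, $\int\gamma|f-z|\le C(\eps\Hc_\eps^{1/2}+\eps^2\Hc_\eps)$. Since $z=\mu(1+\eps\psi_0/T+\Oc(\eps^2))$, the claim follows from \eqref{estGK}.
\end{proof}

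\subsection{A stability estimate}

In this subsection $\delta\in(0,1]$ is arbitrary. Consider smooth functions $u,a_s,E^\star,B^\star$ of $(t,x)$, and smooth functions $\varphi_s(t,x,p)$ whose first derivatives grow at most polynomially in $p$. Set
\[
\ell=p\cdot u+a,\qquad \psi=\ell+\delta\varphi,\qquad f^\star=\mu e^{\eps\psi/T}.
\]
Define $D^\star,\rho^\star,j^\star$ from $(f^\star,E^\star,B^\star)$ as in \eqref{VM}. The residuals are
\begin{align*}
r_\ell&=D^\star\ell-\frac q{\eps\delta}v\cdot E^\star,& r&=r_\ell+\delta D^\star\varphi,\\
r_E&=\pa_tE^\star-\frac1\eps(\na_\eps\times B^\star-j^\star),& r_B&=\pa_tB^\star+\frac1\eps\na_\eps\times E^\star,\\
d_E&=\na_\eps\cdot E^\star-\rho^\star,& d_B&=\na_\eps\cdot B^\star .
\end{align*}
Note that $D^\star f^\star=\eps f^\star r/T$. We measure the residuals by
\[
\Rc^2=\sup_{[0,t_0]}\Big(\sum\int Mr^2+\|r_E\|^2+\|r_B\|^2+\|d_E\|^2+\|d_B\|^2\Big).
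\]

\begin{prop}\label{stab}
Assume that, on $[0,t_0]$ and for some $\Lambda,N>0$,
\begin{equation}\label{hyp}
\begin{gathered}
\|u\|_{C^1}+\|E^\star\|_{L^\infty}\le\Lambda,\qquad |\varphi|+|\na_p\varphi|\le\Lambda\gamma^N,\\
|\ell|+\delta|\varphi|+\eps|r_\ell|\le\Lambda\gamma .
\end{gathered}
\end{equation}
There exist $C,\eps_0>0$, depending only on $t_0,\Lambda,N$, such that for $\eps\le\eps_0$ and every admissible weak solution, $\Hc^\star=\Hc[\psi,E^\star,B^\star]$ satisfies
\[
\sup_{[0,t_0]}\Hc^\star\le C\big(\Hc^\star(0)+\eps^2+\Rc^2\big).
\]
\end{prop}

\begin{proof}
We take $\eps\Lambda\le1/8$, so that Lemma \ref{trunc} applies with $z=f^\star$. Let $\tilde E=E-E^\star$, $\tilde B=B-B^\star$, $\tilde F=\tilde E+v\times\tilde B$, and
\[
f^\flat=\overline{\beta(f,p)},\quad f^\sharp=f-f^\flat,\quad g=\frac{f^\flat-f^\star}\eps,\quad \bar k=\overline{k(f,p)},\quad \bar\eta=\overline{\eta(f|f^\star)} .
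\]
By \eqref{t1} and Jensen's inequality,
\begin{equation}\label{bounds}
\sum\int\frac{g^2}M\le C\Hc^\star,\qquad \frac1{\eps^2}\sum\int\gamma f^\sharp\le4\Hc^\star,\qquad |\bar k|\le C\min(M,\bar\eta).
\end{equation}

\medskip\noindent{\bf The corrected functional.}
Set $\Gc=\Hc^\star+\frac\delta\eps\sum\int f^\sharp\varphi$. Since $\eps\delta|\varphi|\le\gamma/8$, we have $|\Gc-\Hc^\star|\le\frac12\Hc^\star$. Expanding $\Hc^\star$ and using $\Wc+\Dc=\Wc(0)$, we find
\[
\Gc=\Wc(0)-\frac1\eps\sum\int f\ell-\frac\delta\eps\sum\int f^\flat\varphi+\sum\frac T{\eps^2}\int(f^\star-\mu)+Y,
\]
where $Y=\frac12\|E^\star\|^2+\frac12\|B^\star\|^2-\int(E\cdot E^\star+B\cdot B^\star)$. We compute the variation of each term.

By \eqref{mom} and the definition of $r_\ell$, up to an error bounded by $C(\eps\Dc(t)+\int_0^t\Dc)$,
\begin{multline*}
\frac1\eps\sum\Big[\int f\ell\Big]_0^t=\Mc_u(E,B)\\
+\int_0^t\Big(\frac1\eps\sum\int fr_\ell+\frac1\eps\int j\cdot E^\star-\int u\cdot(\rho E^\star+j\times B^\star)\Big).
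\end{multline*}
Next we use \eqref{renorm} with $\Phi=\beta\varphi$. This is allowed by dominated convergence, since $\beta$ and $k$ are $\Oc(M)$. As $D\beta=\frac q\delta k\,v\cdot E$, we get
\[
\frac d{dt}\,\frac\delta\eps\int f^\flat\varphi=\frac1\eps\int f^\flat(r-r_\ell)+\frac q\eps\int f^\flat\tilde F\cdot\na_p\varphi+\frac q\eps\int\bar k\varphi\,v\cdot E .
\]
The equation for $f^\star$ and the Maxwell equations give
\begin{gather*}
\frac d{dt}\,\frac T{\eps^2}\int f^\star=\frac1\eps\int f^\star r,\\
\frac{dY}{dt}=\frac1\eps\int(j\cdot E^\star+j^\star\cdot\tilde E)-\int(\tilde E\cdot r_E+\tilde B\cdot r_B).
\end{gather*}
Finally, $\int\tilde F\cdot\na_pf^\star\,dp=0$ and $T\na_pf^\star=(\eps u+\eps\delta\na_p\varphi-v)f^\star$. Therefore
\[
\frac1\eps j^\star\cdot\tilde E=u\cdot(\rho^\star\tilde E+j^\star\times\tilde B)+\sum\frac q\eps\int f^\star\tilde F\cdot\na_p\varphi\,dp .
\]
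Combining these identities, and using $\Dc\le\Hc^\star$, we obtain
\begin{equation}\label{main}
\Gc(t)\le\Gc(0)+\int_0^t(I_1+I_2+I_3)+I_4+C\eps\Hc^\star(t)+C\int_0^t\Hc^\star,
\end{equation}
where
\begin{align*}
I_1&=-\sum\int gr-\int(\tilde E\cdot r_E+\tilde B\cdot r_B),\\
I_2&=-\sum q\int g\,\tilde F\cdot\na_p\varphi,\\
I_3&=-\frac1\eps\sum\int\big(f^\sharp r_\ell+q\bar k\varphi\,v\cdot E\big),\\
I_4&=-\Mc_u(E,B)+\int_0^t\!\!\int u\cdot\big(\rho E^\star+j\times B^\star+\rho^\star\tilde E+j^\star\times\tilde B\big).
\end{align*}

\medskip\noindent{\bf Study of $I_1$ and $I_2$.}
By \eqref{bounds} and the Cauchy-Schwarz inequality, $|I_1|\le C(\Hc^\star+\Rc^2)$. Since $|v|\le1$ and $\int M\gamma^{2N}dp<\infty$, the same argument gives $|I_2|\le C\Hc^\star$.

\medskip\noindent{\bf Study of $I_3$.}
We have $\eps^{-1}f^\sharp|r_\ell|\le\Lambda\eps^{-2}\gamma f^\sharp$, which is controlled by \eqref{bounds}. In the other term we split $E=\tilde E+E^\star$. The bounds $|\bar k|\le C\bar\eta^{1/2}M^{1/2}$ and $|\bar k|\le C\bar\eta^{3/4}M^{1/4}$, with Young's inequality, give respectively
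\begin{align*}
\eps^{-1}|\bar k|\gamma^N|\tilde E|&\le C\big(\eps^{-2}\bar\eta+M\gamma^{2N}|\tilde E|^2\big),\\
\eps^{-1}|\bar k|\gamma^N|E^\star|&\le C\big(\eps^{-2}\bar\eta+\eps^2M\gamma^{4N}\big).
\end{align*}
Hence $|I_3|\le C(\Hc^\star+\eps^2)$.

\medskip\noindent{\bf Study of $I_4$.}
Subtract the identities \eqref{stress} for $(E,B)$ and for $(\tilde E,\tilde B)$. The result is affine in $(E,B)$ with smooth coefficients. It therefore holds for the weak solution, by mollification in $x$. Using the Maxwell equations and the definition of the residuals, it reads
\[
I_4=-\Mc_u(\tilde E,\tilde B)-\int_0^t\!\!\int u\cdot\big(d_E\tilde E+d_B\tilde B-\eps r_E\times\tilde B+\eps r_B\times\tilde E\big).
\]
By the definition of $\Mc_u$, we deduce that
\[
|I_4|\le C\eps\big(\Hc^\star(t)+\Hc^\star(0)\big)+C\int_0^t(\Hc^\star+\Rc^2).
\]

\medskip\noindent{\bf Conclusion.}
For $\eps$ small, the terms $C\eps\Hc^\star(t)$ are absorbed by the left-hand side of \eqref{main}. Thus
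\[
\Hc^\star(t)\le C\Hc^\star(0)+C\int_0^t(\Hc^\star+\eps^2+\Rc^2).
\]
The function $\Hc^\star$ is bounded, by (ii) and \eqref{t2}, so Gronwall's lemma applies.
\end{proof}

\subsection{Proof of Theorem \ref{thmGK}}

Let $h_1,A_1$ be given by Lemma \ref{corr}. We apply Proposition \ref{stab} with
\[
u=0,\qquad a=-q\phi,\qquad \varphi=h^\circ+\eps h_1,
\]
and with $E^\star,B^\star$ equal to the fields in \eqref{ansatz}. Then $r_B=0$, $d_B=0$ and
\[
r_\ell=-q\pa_t\chi+\eps q\,v\cdot\pa_tA_1 ,
\]
so \eqref{hyp} holds with $N=1$. Since $\Lc h^\circ=0$, equation \eqref{c1} gives
\[
r=S+\Lc h_1+\Oc(\eps\gamma)=\Oc(\eps\gamma).
\]
Expanding the exponential in $f^\star$, we get
\[
\rho^\star=-\Delta_\perp\phi+\Oc(\eps),\qquad j^\star=-\Delta_\perp A+\eps J_1+\Oc(\eps^2).
\]
On the other hand, $\np\cdot A=\np\cdot A_1=0$ implies
\[
\na_\eps\times B^\star=-\Delta_\perp A+\eps(\np\pa_3A_3-\Delta_\perp A_1)+\Oc(\eps^2).
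\]
Hence $d_E=\Oc(\eps)$ and, by \eqref{c2}, $r_E=\Oc(\eps)$. So $\Rc\le C\eps$ and $\Hc^\star(t)\le C(\Hc^\star(0)+\eps^2)$.

Finally, the reference states of $\Hc^\star$ and $\Hc_\eps$ differ by $\eps h_1$ and by $\Oc(\eps)$ in the fields. By \eqref{t2}, $\Hc_\eps\le C(\Hc^\star+\eps^2)$ and $\Hc^\star\le C(\Hc_\eps+\eps^2)$. This proves \eqref{estGK}. \qed

\section{From the Vlasov-Maxwell system to reduced magnetohydrodynamics}\label{sec3}

We now let $\eps$ and $\delta$ go to $0$ independently. The Larmor radii and the Debye lengths both become negligible, so this is also a quasineutral limit.

\subsection{Preliminaries}

Set
\[
w_s=\frac1{T_s}\int\mu_sp_1^2\,dp,\qquad w=\sum w_s .
\]
An integration by parts shows that $w=\sum(\int\gamma\mu\,dp+nT)$, which is the enthalpy density of the equilibrium. The unknowns of reduced MHD are two vector fields $u,B_0$ on $\T^3$, both orthogonal to $b$, and a pressure $\Pi$:
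\begin{equation}\label{RMHD}
\left\{
\begin{aligned}
&(1+w)(\pa_tu+u\cdot\np u)+\np\Pi=\pa_3B_0+B_0\cdot\np B_0,\\
&\pa_tB_0+u\cdot\np B_0=\pa_3u+B_0\cdot\np u,\\
&\np\cdot u=\np\cdot B_0=0 .
\end{aligned}
\right.
\end{equation}
The relativistic Alfv\'en speed is $(1+w)^{-1/2}$. As for ideal MHD, the usual energy method gives a local smooth solution for smooth data. Solutions which do not depend on $x_3$ are those of two-dimensional ideal incompressible MHD.

\subsection{Rigorous convergence result}

\begin{thm}\label{thmMHD}
Let $(u,B_0,\Pi)$ be a smooth solution of \eqref{RMHD} on $[0,t_0]\times\T^3$. There exist $C,\eps_0>0$ such that, for all $\eps\le\eps_0$, all $\delta\in(0,1]$ and every admissible weak solution of \eqref{VM}, the functional
\[
\Hc_{\eps,\delta}=\Hc\big[p\cdot u,\,b\times u,\,B_0\big]
\]
satisfies
\begin{equation}\label{estMHD}
\forall t\in[0,t_0],\qquad \Hc_{\eps,\delta}(t)\le C\big(\Hc_{\eps,\delta}(0)+\eps^2+\delta^2\big).
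\end{equation}
\end{thm}

Thus each species stays close to a thermal distribution drifting at the velocity $\eps u$, although there are no collisions. Data with $\Hc_{\eps,\delta}(0)=\Oc(\eps^2+\delta^2)$ are given in Remark \ref{data}. The proof of Corollary \ref{coroGK} also yields the following.

\begin{coro}
If in addition $\Hc_{\eps,\delta}(0)\le1$, then on $[0,t_0]$
\begin{multline*}
\sum\int\gamma\,\Big|\frac{f-\mu}\eps-\frac\mu T\,p\cdot u\Big|+\|E+u\times b\|+\|B-B_0\|\\
\le C\big(\Hc_{\eps,\delta}(0)^{1/2}+\eps+\delta\big).
\end{multline*}
\end{coro}

\subsection{Proof of Theorem \ref{thmMHD}}

We apply Proposition \ref{stab} with the given $u$. Since $\eps$ and $\delta$ are unrelated, the residuals must contain no term of size $\eps^i/\delta$ or $\delta^i/\eps$. The first kind is removed by an exact drifting equilibrium, and the second by exact functions of the guiding center.

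Below, $N$ is a fixed large integer. We set
\[
E_0=b\times u,\quad F_0=E_0+v\times B_0,\quad \omega=b\cdot(\np\times u),\quad j_0=b\cdot(\np\times B_0).
\]
We write $u=b\times\np\phi$, where $\phi$ is defined for $x_\perp\in\R^2$ and $\np\phi$ is periodic. Then $E_0=-\np\phi$, $u=E_0\times b$ and $\omega=\Delta_\perp\phi$.

\medskip\noindent{\bf The terms of order $1/\delta$.}
For $\eps$ small, define $a_s(t,x)$ by requiring that $\mu^u:=\mu e^{\eps(p\cdot u+a)/T}$ satisfy $\int\mu^u\,dp=n$. Taylor's formula gives, in $C^1$,
\[
a=\eps a_1+\Oc(\eps^2),\qquad a_1=-\frac{w_s}{2n_s}|u|^2 .
\]
Since $T\na_p\mu^u=(\eps u-v)\mu^u$, we have $\int v\mu^u\,dp=\eps nu$. By neutrality,
\begin{equation}\label{neutral}
\sum q\int(1,v)\mu^u\,dp=0 .
\end{equation}
Whatever the choice of $B^\star$, we shall take
\[
E^\star=(b+\eps B^\star)\times u .
\]
Then $E^\star\cdot u=0$ and $(v\times(b+\eps B^\star))\cdot u=v\cdot E^\star$. All the terms of $r_\ell$ containing $1/\delta$ cancel, and
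\begin{equation}\label{rl}
r_\ell=\frac1\eps v\cdot\np(p\cdot u)+p\cdot(\pa_t+v_3\pa_3)u+v\cdot\np a_1+\Oc(\eps).
\end{equation}

\medskip\noindent{\bf The terms of order $1/\eps$.}
Let $\Lc_\delta=\delta\,v\cdot\np+q(v\times b)\cdot\na_p$. It annihilates $p_3$ and $X=x+\frac\delta q\,p\times b$. Set
\[
\varphi^\delta=\frac1\delta\Big(\frac q\delta\big(\phi(X)-\phi(x)\big)-p\cdot u\Big)-\frac q\kappa\Big(1+\frac w2\Big)\omega(X)+\frac q{\kappa'}\,p_3\,j_0(X).
\]
Since $(v\times b)\cdot u=-v\cdot\np\phi$, we have exactly
\begin{equation}\label{exact}
\Lc_\delta\varphi^\delta=-v\cdot\np(p\cdot u).
\end{equation}
Clearly $\delta|\varphi^\delta|\le C\gamma$. As $p\cdot u=(p\times b)\cdot\np\phi$, the first term of $\varphi^\delta$ equals
\[
\frac1q\int_0^1(1-\tau)\,\np^2\phi\big(x+\tau(X-x)\big):(p\times b)^{\otimes2}\,d\tau .
\]
Thus $\varphi^\delta$ has zero mean in $x_\perp$, and is smooth in $(\delta,t,x,p)$ up to $\delta=0$, with derivatives of polynomial growth in $p$. Its value at $\delta=0$ is
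\[
\varphi^0=\frac1{2q}\np^2\phi:(p\times b)^{\otimes2}-\frac q\kappa\Big(1+\frac w2\Big)\omega+\frac q{\kappa'}\,p_3\,j_0 .
\]
This function is even in $p_\perp$, and the coefficients were chosen so that
\begin{equation}\label{moments}
\varrho[\varphi^0]=-\omega,\qquad J[\varphi^0]=j_0b .
\end{equation}
Integrating \eqref{exact} against $\mu\,dp$ and using $\np\cdot u=0$, we get $\np\cdot J[\varphi^\delta]=0$. Hence the field
\[
B^\delta=B_0+\np\times(-\Delta_\perp)^{-1}\big(J[\varphi^\delta]-j_0b\big)
\]
satisfies
\begin{equation}\label{Bd}
\np\times B^\delta=J[\varphi^\delta],\qquad \np\cdot B^\delta=0,\qquad B^\delta=B_0+\Oc(\delta)\ \text{ in }C^1 .
\end{equation}

\medskip\noindent{\bf The last correctors.}
The function
\[
S=p\cdot(\pa_t+v_3\pa_3)u+v\cdot\np a_1+qF_0\cdot\na_p\varphi^0
\]
is $\Oc(\gamma)$. It is odd in $p_\perp$, because the perpendicular part of $F_0$ is even in $p_\perp$ and its third component is odd. Its angular mean therefore vanishes. As in \eqref{inv},
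\[
\varphi_1=\frac\gamma{2\pi q}\int_0^{2\pi}\alpha\,S(t,x,R_\alpha p)\,d\alpha
\]
solves
\begin{equation}\label{phi1}
q(v\times b)\cdot\na_p\varphi_1=-S .
\end{equation}
It is odd in $p_\perp$ and $\Oc(\gamma^2)$. We finally set
\[
\varphi=\varphi^\delta+\frac{\eps\varphi_1}{1+\eps\gamma},\qquad B^\star=B^\delta+\eps\varpi b,\qquad \varpi=\Pi+\frac12\big(|u|^2-|B_0|^2\big).
\]
The denominator ensures that $\delta|\varphi|\le C\gamma$. With \eqref{rl}, we see that \eqref{hyp} holds uniformly in $\eps$ and $\delta$.

\medskip\noindent{\bf Study of $r$.}
We have
\[
\delta D^\star\varphi=\delta(\pa_t+v_3\pa_3)\varphi+\frac1\eps\Lc_\delta\varphi+q(E^\star+v\times B^\star)\cdot\na_p\varphi .
\]
By \eqref{exact} and \eqref{phi1}, this equals
\[
-\frac1\eps v\cdot\np(p\cdot u)-S+qF_0\cdot\na_p\varphi^0+\Oc\big((\eps+\delta)\gamma^N\big).
\]
Adding \eqref{rl}, we obtain $r=\Oc((\eps+\delta)\gamma^N)$.

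\medskip\noindent{\bf Study of $r_B$, $d_B$ and $d_E$.}
By \eqref{Bd}, $d_B=\Oc(\eps)$. Since $\np\times E_0=0$ and $b\times\pa_3E_0=-\pa_3u$,
\[
r_B=\pa_tB_0-\pa_3u+\np\times(B_0\times u)+\Oc(\eps+\delta).
\]
This is $\Oc(\eps+\delta)$, by the second equation of \eqref{RMHD}.

Next we expand $f^\star=\mu^ue^{\eps\delta\varphi/T}$. Thanks to \eqref{neutral},
\[
(\rho^\star,j^\star)=\sum\frac qT\int(1,v)\mu^u\varphi\,dp+\Oc(\eps\delta).
\]
By \eqref{moments}, $\rho^\star=-\omega+\Oc(\eps+\delta)$. As $\na_\eps\cdot E^\star=-\omega+\Oc(\eps)$, we get $d_E=\Oc(\eps+\delta)$.

\medskip\noindent{\bf Study of $r_E$.}
The same expansion gives
\[
j^\star=J[\varphi^\delta]+\eps J_1+\Oc\big(\eps(\eps+\delta)\big),\qquad J_1:=J\Big[\varphi_1+\frac{\varphi^0\,p\cdot u}T\Big].
\]
Using \eqref{Bd}, we find
\[
r_E=\pa_tE_0-b\times\pa_3B_0-\np\varpi\times b+J_1+\Oc(\eps+\delta).
\]
By parity in $p_\perp$, $J_1\cdot b=0$, so $r_E\cdot b=\Oc(\eps+\delta)$. Moreover
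\begin{equation}\label{rEb}
r_E\times b=\pa_tu-\pa_3B_0+\np\varpi+J_1\times b+\Oc(\eps+\delta).
\end{equation}

To compute $J_1\times b$, introduce the symmetric matrix, acting on $b^\perp$,
\[
\mathsf N=\sum\frac q{T^2}\int\frac\mu\gamma\,\varphi^0\,p_\perp\otimes p_\perp\,dp .
\]
Then $J_1=J[\varphi_1]+\mathsf Nu$. Multiply \eqref{phi1} by $\mu p_\perp/T$, integrate by parts and use \eqref{moments}. This gives
\begin{align*}
J[\varphi_1]\times b&=\sum\frac1T\int\mu\,p_\perp S\,dp\\
&=w\pa_tu-\frac w2\np|u|^2+\omega E_0-j_0\,b\times B_0+\mathsf NE_0 .
\end{align*}
Since $u=E_0\times b$, we have $\mathsf NE_0+(\mathsf Nu)\times b=2\mathsf N^0E_0$, where $\mathsf N^0$ is the trace-free part of $\mathsf N$.

Let $\mathsf P=\np^2\phi-\frac\omega2\mathrm{Id}$. Up to a function invariant under the $R_\alpha$, which does not contribute to $\mathsf N^0$, we have $\varphi^0=-\frac1{2q}\mathsf P:p_\perp\otimes p_\perp$. By isotropy and the identity $\int\gamma^{-1}\mu\,p_1^2p_2^2\,dp=T^2w_s$, it follows that $\mathsf N^0=-w\mathsf P$. Hence
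\[
2\mathsf N^0E_0=w\big(\np|u|^2+\omega E_0\big).
\]
Finally,
\[
u\cdot\np u=\tfrac12\np|u|^2+\omega E_0,\qquad B_0\cdot\np B_0=\tfrac12\np|B_0|^2+j_0\,b\times B_0 .
\]
Altogether,
\[
J_1\times b=w\pa_tu+(1+w)\,u\cdot\np u-B_0\cdot\np B_0+\tfrac12\np\big(|B_0|^2-|u|^2\big).
\]
We insert this in \eqref{rEb}. By the choice of $\varpi$, the terms of order one form exactly the first equation of \eqref{RMHD}. Thus $r_E=\Oc(\eps+\delta)$.

\medskip\noindent{\bf Conclusion.}
We have proved that $\Rc\le C(\eps+\delta)$, so Proposition \ref{stab} yields $\Hc^\star(t)\le C(\Hc^\star(0)+\eps^2+\delta^2)$. Now $\psi-p\cdot u=\Oc((\eps+\delta)\gamma^N)$, and $E^\star-E_0$, $B^\star-B_0$ are $\Oc(\eps+\delta)$. By \eqref{t2}, each of $\Hc^\star$ and $\Hc_{\eps,\delta}$ is bounded by a constant times the other, plus $C(\eps^2+\delta^2)$. This proves \eqref{estMHD}. \qed

\begin{rque}\label{data}
For small $\eps$, the values at $t=0$ of $\mu^u(1-\eps\delta q\omega/\kappa')$, $E_0$ and $B_0$ are allowed in Theorem \ref{Cauchy}. They give $\Hc_{\eps,\delta}(0)=\Oc(\eps^2+\delta^2)$.
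\end{rque}

\section{Appendix A: Admissible weak solutions}

We prove Theorem \ref{Cauchy}. Here $\eps$ and $\delta$ are fixed. Let $\zeta_i\ge0$ be an even mollifier in $x$ at scale $1/i$. We replace $(E,B)$ by $\zeta_i*(E,B)$ in the Vlasov equation and $(\rho,j)$ by $\zeta_i*(\rho,j)$ in the Maxwell equations, and we mollify the initial fields. The force is then smooth and bounded, and the usual fixed point argument gives a global solution $(f^i,E^i,B^i)$; see \cite{DL,Rein}.

The function $f^i$ is transported by a measure preserving flow, so it is uniformly bounded and satisfies \eqref{renorm} with the mollified fields. The free energy is constant in time and converges to $\Wc(0)$. By \eqref{t1} with $z=\mu$,
\begin{equation}\label{tail}
\gamma f^i\le2\gamma M+4T\eta(f^i|\mu).
\end{equation}
Hence $\int\gamma f^i$ is bounded. By interpolation, $\rho^i$ and $j^i$ are bounded in $L^\infty_tL^{4/3}_x$.

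The equations give weak equicontinuity in time. Along a subsequence, $(E^i,B^i)$ converges weakly in $L^2$ for every $t$, and $f^i(t)$ generates a Young measure for every $t$. The Maxwell equations pass to the limit.

We now use the averaging lemma of \cite{DL} (see \cite{Rein} for the relativistic case). It states that if $z_i$ and $G_i$ are bounded in $L^2_{loc}$ and $(\eps\pa_t+v\cdot\na_\eps)z_i=\na_p\cdot G_i$, then $\int z_i\vartheta\,dp$ is relatively compact in $L^2_{loc}(dt\,dx)$ for all $\vartheta\in C^\infty_c(\R^3)$. Applied to $z_i=\Phi_1(f^i)$, it gives \eqref{renorm} for $\Phi=\Phi_1(\xi)\vartheta(p)\Phi_2(t,x)$. The general case follows by density.

For $R>0$, set
\[
\Dc_{i,R}(t)=\sum\frac T{\eps^2}\int_{|p|>R}\eta(f^i|\mu)+\frac12\|E^i-E\|^2+\frac12\|B^i-B\|^2 .
\]
These functions are uniformly bounded. By weak convergence and the conservation of the free energy, $\lim_R\lim_i\Dc_{i,R}(t)=\Dc(t)$ for every $t$. This proves (ii).

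For the regularized system, the expression on the left of \eqref{mom} equals
\[
\int_0^t\!\!\int u\cdot\big(\rho^i\,\zeta_i*E^i-(\zeta_i*\rho^i)E^i\big),
\]
plus a similar term with $j^i$ and $B^i$. Both tend to $0$, because
\[
\|u\cdot(\zeta_i*E^i)-\zeta_i*(u\cdot E^i)\|_{L^4}\le Ci^{-1}\|\zeta_i\|_{L^{4/3}}\|E^i\|\le Ci^{-1/4}.
\]
By weak convergence,
\[
\Mc_u(E^i,B^i)=\Mc_u(E,B)+\Mc_u(E^i-E,B^i-B)+o(1).
\]
The integrals of $f^i$ against bounded weights, and those over $|p|\le R$, converge. The remaining ones, over $|p|>R$, are estimated by \eqref{tail}. The left-hand side of \eqref{mom} is therefore at most
\[
C_0\|u\|_{C^1}\Big(\eps\Dc_{i,R}(t)+\eps\Dc_{i,R}(0)+\int_0^t\Dc_{i,R}\Big),
\]
up to terms which vanish as $i\to\infty$ and then $R\to\infty$. Since $\Dc(0)=0$, dominated convergence gives (iii). \qed

\section{Appendix B: Smooth solutions of the gyrokinetic system}

We prove Theorem \ref{GKcauchy}. Let $\mathcal X$ be the Hilbert space of families $h(X,p)$ which are invariant under the $R_\alpha$ and have zero mean in $X_\perp$, with scalar product $(h,h')=\sum T^{-1}\int\mu hh'$. Set $|h|_m^2=\sum_{|\alpha|\le m}(\pa_X^\alpha h,\pa_X^\alpha h)$.

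Given $h$, define $\phi$ and $A$ by the second line of \eqref{GK}. Let $\Kc h=q\langle\chi\rangle$ and $V[h]=b\times\na_X\langle\chi\rangle$. The system becomes
\begin{equation}\label{abs}
\pa_t(1-\Kc)h+v_3\pa_3h+V[h]\cdot\na_Xh=0 .
\end{equation}
The field $V[h]$ is perpendicular and divergence free, so the last term belongs to $\mathcal X$ for regular $h$.

The operator $\Kc$ is bounded and commutes with $\na_X$. It is symmetric, because
\[
(\Kc h,h')=\int\varrho[h'^\circ]\,(\kappa-\Delta_\perp)^{-1}\varrho[h^\circ]-\int J[h'^\circ]\cdot(-\Delta_\perp)^{-1}J[h^\circ].
\]
The Cauchy-Schwarz inequality gives $\|\varrho[h^\circ]\|^2\le\kappa(h,h)$, and $-\Delta_\perp\ge1$ on functions of zero mean. Therefore $1-\Kc\ge(1+\kappa)^{-1}$.

Since $|v|\le1$, we also have $\sup_p\|V[h](\cdot,p)\|_{H^m}\le C_m|h|_m$. We apply the Moser commutator estimate at fixed $p$ and integrate against $\mu\,dp$. For $m\ge3$, this gives the a priori bound
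\[
\frac d{dt}\sum_{|\alpha|\le m}\big((1-\Kc)\pa_X^\alpha h,\pa_X^\alpha h\big)\le C_m|h|_3\,|h|_m^2 .
\]
In the same way, two solutions satisfy
\[
\frac d{dt}\big((1-\Kc)(h-h'),h-h'\big)\le C|h'|_3\,|h-h'|_0^2 ,
\]
which proves uniqueness.

Truncating \eqref{abs} to the Fourier modes in $X$ of size at most $i$ gives an ordinary differential equation in $\mathcal X$, which obeys the same bounds. Its solutions exist on an interval $[0,t_0]$ depending only on $|h^\ini|_3$, and are bounded there in every norm $|\cdot|_m$. By the second estimate, in which the truncation adds an error $\Oc(1/i)$, they form a Cauchy sequence. The limit solves \eqref{abs}, and by the equation it is smooth in time for every norm $|\cdot|_m$.

Consequently $\phi$ and $A$ are smooth on $[0,t_0]\times\T^3$, and all derivatives of $\langle\chi\rangle$ in $(t,X,p)$ are bounded. The first line of \eqref{GK} is now a linear transport equation in $X$, with parameter $p$. Its coefficients, source and datum are bounded with all their derivatives. By the method of characteristics, so is $h$. \qed

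\end{document}
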